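\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}

\begin{document}

\title{Twists of $GL(3)$ $L$-functions and rational approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a fixed Hecke--Maass cusp form $\pi$ for $SL(3,\mathbb Z)$ and a primitive Dirichlet character $\chi$ of arbitrary conductor $M$, we give a short proof that
\begin{align*}
L\left(\tfrac12,\pi\otimes\chi\right)\ll M^{3/4-1/60+\eps}.
\end{align*}
This contains Munshi's bound $M^{3/4-1/308+\eps}$ for prime $M$. The character is discarded in the first step. What remains is a statement on rational approximation and a large sieve inequality for Kloosterman sums.
\end{abstract}

\maketitle

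\section{Introduction}
\label{intro}

Munshi \cite{Mu3} showed that the twist of a fixed $GL(3)$ $L$-function by a character of prime conductor $M$ is $O(M^{3/4-1/308+\eps})$ at the central point, where convexity gives only the exponent $3/4+\eps$. His proof, like the conditional one in \cite{Mu2} before it, uses the Petersson formula as a delta symbol. This note gives a short direct proof of a stronger statement.

\begin{thm}
\label{main}
Fix a Hecke--Maass cusp form $\pi$ for $SL(3,\mathbb Z)$. For every primitive Dirichlet character $\chi$ of conductor $M$, prime or not,
\begin{align*}
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,\eps} M^{3/4-1/60+\eps}.
\end{align*}
\end{thm}

The closest earlier work, and the simplest previous proof known to us, is that of Holowinsky and Nelson \cite{HN}. They express $\chi$ through additive characters and twisted Kloosterman sums, amplify this identity over two sets of primes, and estimate the two resulting sums. One of these requires a correlation bound for Kloosterman sums, which they prove one prime power at a time, using $p$-adic stationary phase. Their method also underlies \cite{Lin,KLMS,Be,Sc}. For prime $M$ it saves $1/36$ in the exponent, and Sharma \cite{Sh} saves $1/32$; we do not reach these values. Composite moduli with a suitable factorization are treated in \cite{Mu1,LM}.

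The proof below needs no such identity, no twisted Kloosterman sums, no sums over primes and no local analysis. Its only non-elementary inputs are the approximate functional equation, the Rankin--Selberg bound with the Hecke relations, the $GL(3)$ Voronoi formula (used once), and Weil's bound (used once). The ideas that it shares with earlier proofs are listed at the end of Section~\ref{outline}.\\

Let $\lambda(m,n)$ be the normalized Fourier coefficients of $\pi$. They satisfy (see \cite{G}) the Rankin--Selberg bound
\begin{align}
\label{RS}
\sum_{n\leq x}|\lambda(1,n)|^2\ll x^{1+\eps}
\end{align}
and the relations
\begin{align}
\label{hecke}
\lambda(n,d)=\sum_{m|(n,d)}\mu(m)\lambda(n/m,1)\lambda(1,d/m),\qquad \lambda(n,1)=\overline{\lambda(1,n)}.
\end{align}
The conductor of $\pi\otimes\chi$ is $M^3$. So the approximate functional equation \cite[Theorem~5.3, Proposition~5.4]{IK} and a smooth partition of unity give
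\begin{align}
\label{afe}
L\left(\tfrac12,\pi\otimes\chi\right)\ll 1+M^\eps\sup_{N,V}\frac{|\mathcal S(N)|}{\sqrt N},\qquad
\mathcal S(N)=\sum_{n\geq1}\lambda(1,n)\chi(n)V\left(\frac nN\right),
\end{align}
where $1/2\leq N\leq M^{3/2+\eps}$ and $V$ is smooth, supported in $[1,2]$, with $V^{(j)}\ll_j1$. By \eqref{RS} the lengths $N<M^{4/3}$ contribute $O(M^{2/3+\eps})$, which is acceptable. From now on $M$ is large and
\begin{align}
\label{param}
M^{4/3}\leq N\leq M^{3/2+\eps},\qquad R=N^{1/2}M^{-1/12},\qquad L=M^{1/10}.
\end{align}

Expand $\chi$ in additive characters. Its Gauss sum has absolute value $\sqrt M$, and so
\begin{align}
\label{gauss}
|\mathcal S(N)|\leq\frac1{\sqrt M}\;\sumstar_{a\bmod M}\left|F\left(\frac aM\right)\right|,\qquad
F(x)=\sum_{n\geq1}\lambda(1,n)e(nx)V\left(\frac nN\right).
\end{align}
The character plays no further part. Orthogonality, Cauchy's inequality and \eqref{RS} give
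\begin{align}
\label{parseval}
\sum_{a\bmod M}\left|F\left(\frac aM\right)\right|^2
=M\sum_{v\bmod M}\Bigl|\sum_{n\equiv v\bmod M}\lambda(1,n)V\left(\frac nN\right)\Bigr|^2\ll N^2M^\eps,
\end{align}
which recovers the convexity bound. We shall improve on \eqref{parseval} after removing a few residues. Call a reduced residue $a\bmod M$ \emph{good} if there are integers $b,r,\ell$ with
\begin{align}
\label{good}
\left|\frac aM-\frac b{r\ell}\right|\leq\frac1N,\qquad 1\leq r\leq R,\qquad 1\leq\ell\leq L,
\end{align}
and call it \emph{bad} otherwise. The theorem rests on two independent statements.

\begin{proposition}
\label{prop1}
The number of bad residues is $O\bigl(M^{1+\eps}N/(RL)^2\bigr)$.
\end{proposition}

\begin{proposition}
\label{prop2}
The good residues satisfy
\begin{align*}
\sum_{a\;\mathrm{good}}\left|F\left(\frac aM\right)\right|^2\ll M^\eps\left\{R^4L^3+\frac{MN^{3/2}L^{1/2}}{R^{1/2}}\right\}.
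\end{align*}
\end{proposition}

To deduce the theorem, apply Cauchy's inequality in \eqref{gauss} to the bad and the good residues separately. Use Proposition~\ref{prop1} with \eqref{parseval} for the former, and Proposition~\ref{prop2} for the latter. With the values \eqref{param} this gives
\begin{align*}
\frac{|\mathcal S(N)|^2}{N}
&\ll M^\eps\left\{\frac{N^2}{(RL)^2}+\frac{R^4L^3}{N}+\frac{MN^{1/2}L^{1/2}}{R^{1/2}}\right\}\\
&=M^\eps\left\{2NM^{-1/30}+N^{1/4}M^{131/120}\right\}\ll M^{3/2-1/30+\eps}.
\end{align*}
In view of \eqref{afe}, Theorem~\ref{main} follows.\\

\textbf{Notation:} The letter $\eps$ denotes a small positive number which may change from line to line. Implied constants may depend on $\eps$ and $\pi$. We write $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(-x\xi)\,\mathrm dx$. A star restricts a sum to reduced residues, $\bar x$ is the inverse of $x$ to the relevant modulus, and
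$$
S(u,n;q)=\sumstar_{x\bmod q}e\left(\frac{u\bar x+nx}{q}\right).
$$
Finally $\tau$ is the divisor function and $[c,c']$ is the least common multiple.

\section{Outline of the proof}
\label{outline}

This section only explains the choice of parameters and the origin of the ideas. Take $N=M^{3/2}$ and ignore factors $M^\eps$. If $x$ lies within $1/N$ of a reduced fraction $b/c$, the Voronoi formula turns $F(x)$ into a combination of the sums $S(\bar b,\pm n;c)$ with $n\leq c^3/N$. For different $b$ these are nearly orthogonal as functions of $n$. As a result, all the points $a/M$ attached to one denominator $c$ contribute at most about $c^3$ to $\sum_a|F(a/M)|^2$. A typical point needs $c\approx N^{1/2}$, and summing over such $c$ merely returns the bound $N^2$ of \eqref{parseval}.

However, near orthogonality survives in the larger family of denominators $r\ell$, with $r$ fixed and $\ell\leq L$. There are only $R$ such families, so the total becomes $R(RL)^3$. If $(RL)^2=NK$, this is $N^2K^2/L$. The price is that a proportion up to $1/K$ of the residues may have no approximation of this shape, and these cost $N^2/K$. The error in the orthogonality contributes $N^2LK^{-1/4}M^{-1/8}$. The three terms agree for $L=K^3$ and $K=M^{1/30}$, which is \eqref{param}.\\

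Several ingredients come from earlier work. The use of a modulus $r\ell$, with $r$ outside and $\ell$ inside Cauchy's inequality, is due to Munshi \cite{Mu3}. Holowinsky and Nelson \cite[\S4]{HN} follow it with the same sequence of Voronoi, Cauchy and Poisson as here. The Poisson summation and the divisor count in Section~\ref{bad} are what remains of their identity and amplifier \cite[\S3, \S5]{HN} once $\chi$ and $\pi$ are removed. Covering most points by fractions with convenient denominators is the principle of Jutila's circle method \cite{J}. Kowalski, Lin, Michel and Sawin \cite{KLMS} showed, for prime $M$, that only the size of the Fourier transform of $\chi$ matters. They also remarked that Fourier inversion would give a direct proof if one had the pointwise bound $F(a/M)\ll N^{2/3-\delta}$. Our point is that such a bound is easy to prove directly on average over $a$.

\section{Counting the bad residues}
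\label{bad}

Here we prove Proposition~\ref{prop1}. Put
$$
T=\frac{RLM}{4N},\qquad H=\frac{M^{1+\eps}}{R}.
$$
By \eqref{param} we have $T\geq1$ and $HTL\leq M^{13/15+\eps}<M/2$. Let $\mathcal P$ be the set of pairs of integers $(\ell,t)$ with $L/2\leq\ell\leq L$, $(\ell,M)=1$ and $1\leq t\leq T$. There are $\varphi(M)L/(2M)+O(\tau(M))$ choices for $\ell$, so $|\mathcal P|\gg LTM^{-\eps}$.

Suppose that $ar\ell=t+bM$, with $(\ell,t)\in\mathcal P$ and $R/2\leq r\leq R$. Then
$$
\left|\frac aM-\frac b{r\ell}\right|=\frac t{Mr\ell}\leq\frac1N,
$$
and $a$ is good. So if $a$ is bad, the class $\overline{a\ell}\,t\bmod M$ has no element in $[R/2,R]$. Fix a smooth function $U\geq0$, supported in $[1/2,1]$, with $\hat U(0)=1$. For bad $a$ and $(\ell,t)\in\mathcal P$, Poisson summation gives
$$
0=\frac MR\sum_{r\equiv\overline{a\ell}\,t\bmod M}U\left(\frac rR\right)
=1+\sum_{h\neq0}\hat U\left(\frac{hR}M\right)e\left(\frac{\overline{a\ell}\,ht}{M}\right).
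$$
The terms with $|h|>H$ total at most $1/2$ in absolute value. Summing over $\mathcal P$ we find that $|D(\bar a)|\geq|\mathcal P|/2$ for every bad $a$, where
$$
D(z)=\sum_{0<|h|\leq H}\;\sum_{(\ell,t)\in\mathcal P}\hat U\left(\frac{hR}M\right)e\left(\frac{z\bar\ell ht}{M}\right).
$$

Since $|\hat U|\leq1$, the sum $\sum_{z\bmod M}|D(z)|^2$ is at most $M$ times the number of solutions of
$$
ht\ell'\equiv h't'\ell\bmod M
$$
in the above ranges. Both sides are non-zero integers of absolute value less than $M/2$, so they are equal. By the divisor bound there are $O(M^\eps HTL)$ solutions. Hence the number of bad residues is
$$
\ll\frac{M^{1+\eps}HTL}{|\mathcal P|^2}\ll\frac{M^{2+\eps}}{RLT}\ll\frac{M^{1+\eps}N}{(RL)^2}.
$$
This proves Proposition~\ref{prop1}.

\section{Applying the Voronoi formula}
\label{voronoi}

The remaining sections prove Proposition~\ref{prop2}. We use the Voronoi formula of Miller and Schmid \cite{MS}, in the form recorded in \cite[\S2.3]{HN} and \cite[Lemma~4.2]{KLMS}. For $(b,c)=1$ and $\phi\in C_c^\infty(0,\infty)$ it states that
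\begin{align}
\label{vor}
\sum_{n\geq1}\lambda(1,n)e\left(\frac{bn}c\right)\phi\left(\frac nN\right)
=c\sum_\pm\sum_{d|c}\sum_{n\geq1}\frac{\lambda(n,d)}{nd}\,S\left(\bar b,\pm n;\frac cd\right)\Phi_\pm\left(\frac{nd^2N}{c^3}\right),
\end{align}
where, for any $\sigma\geq-1/2$,
\begin{align*}
\Phi_\pm(y)=\frac1{2\pi i}\int_{(\sigma)}y^{-s}G_\pm(s)\tilde\phi(-s)\,\mathrm ds .
\end{align*}
Here $\tilde\phi$ is the Mellin transform of $\phi$. The functions $G_\pm$ depend only on $\pi$. In the half-plane $\operatorname{Re}s\geq-1/2$ they are holomorphic, with polynomial growth in vertical strips. Put
$$
X=\frac{M^\eps(RL)^3}{N}.
$$

\begin{lem}
\label{lem-vor}
Let $(b,c)=1$, $1\leq c\leq RL$ and $|x-b/c|\leq1/N$. Then
\begin{align*}
|F(x)|^2\ll1+NM^\eps\sum_\pm\sum_{d|c}\int_{\mathbb R}\frac1c\,\Bigl|\sum_{1\leq n\leq X/d^2}\frac{\lambda(n,d)}{n^{1/2+i\xi}}\,S\left(\bar b,\pm n;\frac cd\right)\Bigr|^2\frac{\mathrm d\xi}{1+\xi^2}.
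\end{align*}
\end{lem}

\begin{proof}
The sum $F(x)$ is the left side of \eqref{vor} with $\phi(y)=V(y)e(N(x-b/c)y)$. We have $\phi^{(j)}\ll_j1$. Hence $G_\pm(s)\tilde\phi(-s)\ll_\sigma(1+\xi^2)^{-1}$ for $s=\sigma+i\xi$, uniformly in $x$, $b$ and $c$. Taking $\sigma$ large shows that the terms with $nd^2>X$ contribute $O(1)$. In the other terms take $\sigma=-1/2$, move the finite sum over $n$ inside the integral, and note that
$$
\frac c{nd}\left(\frac{nd^2N}{c^3}\right)^{1/2}=\left(\frac N{cn}\right)^{1/2}.
$$
Now apply Cauchy's inequality in $\pm$, $d$ and $\xi$.
\end{proof}

\section{A character sum}
\label{charsum}

For integers $q,q'\geq1$ and $u,u',k$, with $(u',q')=1$, put
\begin{align}
\label{C}
\mathfrak C(k)=\mathop{\sumstar_{x\bmod q}\;\;\sumstar_{x'\bmod q'}}_{xq'-x'q\equiv k\bmod qq'}e\left(\frac{u\bar x}q-\frac{u'\bar x'}{q'}\right).
\end{align}
Instead of factoring this sum into prime powers, we view it as a sum to the modulus $k$. The matrix calculation is the familiar one by which double cosets give Kloosterman sums. We use Weil's bound in the form \cite[Corollary~11.12]{IK}
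\begin{align}
\label{weil}
|S(m,n;q)|\leq\tau(q)\,(m,n,q)^{1/2}q^{1/2}.
\end{align}

\begin{lem}
\label{lem-char}
For $k\neq0$ we have $|\mathfrak C(k)|\leq\tau(q)\,\tau(|k|)\,|k|^{1/2}$.
\end{lem}

\begin{proof}
After adding a multiple of $q'$ to $u'$, we may assume that $(u',k)=1$. Given a pair $(x,x')$ in \eqref{C}, choose representatives with $xq'-x'q=k$, and form matrices in $SL(2,\mathbb Z)$
$$
\gamma=\begin{pmatrix}x&*\\q&y\end{pmatrix},\qquad
\gamma'=\begin{pmatrix}x'&*\\q'&y'\end{pmatrix},\qquad
\delta=\gamma^{-1}\gamma'=\begin{pmatrix}w&*\\k&w'\end{pmatrix}.
$$
Then $y\equiv\bar x\bmod q$, $y'\equiv\bar x'\bmod q'$ and $w'\equiv\bar w\bmod k$. The lower left entries of $\gamma'=\gamma\delta$ and $\gamma=\gamma'\delta^{-1}$ give
\begin{align}
\label{entries}
q'=qw+ky,\qquad q=q'w'-ky'.
\end{align}
Therefore
$$
\frac{uy}q-\frac{u'y'}{q'}=-\frac{uw+u'w'}{k}+\frac{uq'}{qk}+\frac{u'q}{q'k},
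$$
and the last two terms do not depend on $(x,x')$.

By \eqref{entries} the classes $w\bmod k$ and $y\bmod q$ determine each other. The latter determines $x\bmod q$, and hence $x'\bmod q'$. So $(x,x')\mapsto w\bmod k$ is well defined and injective. Its image is the set of reduced classes $w$ for which $y=(q'-qw)/k$ is an integer coprime to $q$. Indeed, for such $w$ we can complete the row $(q,y)$ to a matrix $\gamma$ and the column $(w,k)$ to a matrix $\delta$, and take $\gamma'=\gamma\delta$.

By M\"obius inversion, the condition that $(q'-qw)/k$ be an integer coprime to $q$ is detected by
$$
\sum_{\substack{m|q\\mk\,|\,q'-qw}}\mu(m)=\sum_{m|(q,q')}\frac{\mu(m)}{|k|}\sum_{j\bmod k}e\left(\frac{j(q'-qw)}{mk}\right).
$$
Summing over the reduced classes $w\bmod k$ we obtain
$$
|\mathfrak C(k)|\leq\sum_{m|(q,q')}\frac1{|k|}\sum_{j\bmod k}\left|S\left(u',\,u+\frac{jq}m;\,|k|\right)\right|.
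$$
As $(u',k)=1$, the claim follows from \eqref{weil}.
\end{proof}

\section{Duality and Poisson}
\label{sieve}

\begin{lem}
\label{lem-sieve}
Let $d\geq1$. Let $\mathcal B$ be a set of reduced fractions $b/c$, distinct modulo $1$, with $d|c$ and $1\leq c\leq RL$. Suppose that $[c,c']\leq RL^2$ for any two of the denominators. Then for all complex numbers $\alpha_n$,
\begin{align*}
\sum_{b/c\in\mathcal B}\frac1c\,\Bigl|\sum_{|n|\leq X/d^2}\alpha_nS\left(\bar b,n;\frac cd\right)\Bigr|^2
\ll\frac{M^\eps}d\left(X+\frac{|\mathcal B|RL^2}{X^{1/2}}\right)\sum_n|\alpha_n|^2.
\end{align*}
\end{lem}

\begin{proof}
Put $Y=2X/d^2$ and $W(x)=(\sin(\pi x)/\pi x)^2$. Then $W\geq0$, $W\gg1$ on $[-1/2,1/2]$, and $\hat W(\xi)=\max(0,1-|\xi|)$. By duality it suffices to bound
$$
\sum_{n\in\mathbb Z}W\left(\frac nY\right)\Bigl|\sum_{b/c\in\mathcal B}\frac{\beta_{b/c}}{\sqrt c}\,S\left(\bar b,n;\frac cd\right)\Bigr|^2
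$$
when $\sum|\beta_{b/c}|^2=1$. Expand the square and use $2|\beta\beta'|\leq|\beta|^2+|\beta'|^2$. The result is at most
\begin{align}
\label{gram}
\max_{b/c\in\mathcal B}\;\sum_{b'/c'\in\mathcal B}\frac1{\sqrt{cc'}}\,\Bigl|\sum_{n\in\mathbb Z}W\left(\frac nY\right)S(\bar b,n;q)\overline{S(\bar b',n;q')}\Bigr|,
\end{align}
where $q=c/d$ and $q'=c'/d$. Open the Kloosterman sums, and apply Poisson summation in the form
$$
\sum_{n\in\mathbb Z}W\left(\frac nY\right)e\left(\frac{nx}q-\frac{nx'}{q'}\right)=Y\sum_{k\equiv xq'-x'q\bmod qq'}\hat W\left(\frac{kY}{qq'}\right).
$$
The sum over $n$ in \eqref{gram} is then at most
$$
Y\sum_{|k|\leq qq'/Y}|\mathfrak C(k)|
$$
in absolute value, where $\mathfrak C(k)$ is given by \eqref{C} with $u=\bar b$ and $u'=\bar b'$.

For $k=0$ the congruence in \eqref{C} says that the reduced fractions $x/q$ and $x'/q'$ agree modulo $1$. So $\mathfrak C(0)$ vanishes unless $c=c'$. In that case it is a Ramanujan sum, of absolute value at most $(\bar b-\bar b',q)\leq(b-b',c)$. The numerators $b'$ are distinct modulo $c$, so the contribution of $k=0$ to \eqref{gram} is at most
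$$
\frac Yc\sum_{v\bmod c}(v,c)\leq Y\tau(c)\ll\frac{M^\eps X}{d^2}.
$$

For $k\neq0$ the sum $\mathfrak C(k)$ is empty unless $(q,q')$ divides $k$. By Lemma~\ref{lem-char}, these $k$ contribute, for each $b'/c'$,
$$
\ll M^\eps\frac Y{\sqrt{cc'}}\cdot\frac{(qq'/Y)^{3/2}}{(q,q')}
=M^\eps\frac{[c,c']}{d^2Y^{1/2}}\leq M^\eps\frac{RL^2}{dX^{1/2}}.
$$
Summing over $b'/c'$ gives the second term of the bound.
\end{proof}

We can now prove Proposition~\ref{prop2}. For each good residue $a$ fix one approximation \eqref{good}, and write it in lowest terms as $b/c$. Thus $c$ divides $r\ell$. Since $2/N<1/M$, different residues give fractions that are distinct modulo $1$. Sort these fractions into sets $\mathcal B_r$ according to the chosen value of $r\leq R$, so that $\sum_r|\mathcal B_r|\leq M$. Two denominators from the same $\mathcal B_r$ have a common multiple $r\ell\ell'\leq RL^2$.

Apply Lemma~\ref{lem-vor} to each good $a/M$. For fixed $r$, $d$, $\xi$ and sign, apply Lemma~\ref{lem-sieve} to $\{b/c\in\mathcal B_r:d|c\}$. Here we take $\alpha_{\pm n}=\lambda(n,d)n^{-1/2-i\xi}$ for $1\leq n\leq X/d^2$, with the chosen sign, and all other coefficients zero. This gives
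$$
\sum_{a\;\mathrm{good}}\left|F\left(\frac aM\right)\right|^2
\ll M+NM^\eps\left(RX+\frac{MRL^2}{X^{1/2}}\right)\sum_{n,d\leq X}\frac{|\lambda(n,d)|^2}{nd}.
$$
By \eqref{hecke}, Cauchy's inequality and \eqref{RS},
$$
\sum_{n,d\leq X}\frac{|\lambda(n,d)|^2}{nd}\ll M^\eps\sum_{m\geq1}\frac1{m^2}\Bigl(\sum_{n\leq X}\frac{|\lambda(1,n)|^2}n\Bigr)^2\ll M^\eps.
$$
Inserting $X=M^\eps(RL)^3/N$ we obtain Proposition~\ref{prop2}, and with it Theorem~\ref{main}.

\end{document}
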